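\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand\Pf{{\noindent \bf Proof: }}
\newcommand\done{\hfill $\blacksquare$ \vspace{0.15 in}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\Kb{\overline{K}}
\newcommand\GK{\mathcal{G}}
\newcommand\p{\mathfrak{p}}
\newcommand\q{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[An isogeny theorem for Galois towers of iterates]
{An isogeny theorem for Galois towers of iterates, and the prime divisors of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be rational maps of degree $d\ge 2$ over a number field. We show that every Galois-equivariant isomorphism between an infinite backward orbit of $f$ and one of $g$, viewed as rooted trees, is algebraic: its graph lies on finitely many curves that are periodic under $(f,g)$. The only hypothesis is that $f$ have a wandering critical orbit of odd multiplicity, which holds for every critically infinite quadratic polynomial and for a very general map of any degree. This is an analogue of Faltings' isogeny theorem. For polynomials satisfying the hypothesis, it removes the $abc$ conjecture and Vojta's conjecture from a theorem of Peng and Tucker. We deduce that a stable, critically infinite quadratic polynomial is determined by the field its iterated preimages generate, and, if it is monic with integer coefficients, by the prime divisors of its iterates. The proof takes place at a single prime of good reduction and uses the fact that critical orbits become finite there.
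\end{abstract}

\maketitle

\section{Introduction}

Consider a recurrence $a_n=f(a_{n-1})$ with $f\in\Z[x]$, and write $f^n$ for the $n$th iterate of $f$. As $a_0$ ranges over $\Z$, the primes that can divide $a_n$ form the set
$$\mathcal P(f^n)=\{p \text{ prime} : f^n \text{ has a root modulo } p\}.$$
For the two best-known quadratic recurrences these sets are given by congruences. The Fermat numbers come from $f=x^2-2x+2$, and the odd primes in $\mathcal P(f^n)$ are those with $p\equiv1 \bmod 2^{n+1}$. The Lucas--Lehmer sequence comes from $f=x^2-2$, and the condition is $p\equiv\pm1\bmod 2^{n+2}$. In general one must study the Galois action on the roots of $f^n$. Odoni \cite{odoni} treated Sylvester's sequence in this way, and Jones \cite{jones} showed that the prime divisors of every orbit have density zero for four infinite families of quadratic $f$. Jones's argument passes from the critical orbit of $f$ to the Galois tower, and from the tower to the primes. Here we ask whether one can go back. Do the primes determine the tower, and does the tower determine $f$?

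Let $K$ be a number field, $\GK=\Gal(\Kb/K)$, and let $f,g\in K(x)$ have degree $d\ge2$. For $\alpha\in\PP^1(K)$, the set $T(f,\alpha)=\bigsqcup_{n\ge0}f^{-n}(\alpha)$ is a rooted tree on which $\GK$ acts. A {\em $K$-isomorphism} $\varphi:T(f,\alpha)\to T(g,\beta)$ is an isomorphism of rooted trees commuting with $\GK$. Its {\em graph} is the set of points $(v,\varphi v)$ in $\PP^1\times\PP^1$.

These trees are the dynamical counterparts of Tate modules. Faltings \cite{faltings} proved that Galois-equivariant maps of Tate modules come from algebraic maps of abelian varieties. Peng and Tucker \cite{pt} recently took up the corresponding problem for polynomials. They construct $K$-isomorphisms from suitable curves that are periodic under $(f,g)$. In the other direction, they show for postcritically infinite polynomials that a $K$-isomorphism can exist only if $(\alpha,\beta)$ lies on a non-fibral periodic curve \cite[Theorem 0.3]{pt}. This converse assumes both the $abc$ conjecture and Vojta's conjecture for blow-ups of $\PP^1\times\PP^1$.

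To state our results we need one definition. Say that two critical points $\gamma,\gamma'$ of $f$ {\em collide} if $f^k(\gamma)=f^k(\gamma')$ for some $k\geq 0$. This is an equivalence relation. Call a class {\em odd} if the sum of $e_\gamma-1$ over its members is odd, where $e_\gamma$ is the local degree. We say that $f$ {\em has an odd wandering critical orbit} if the points of some odd class have infinite forward orbit. This holds for every critically infinite quadratic polynomial. It also holds whenever $f$ has a simple critical point that has infinite orbit and collides with no other.

\begin{theorem}\label{mainone}
Let $f,g\in K(x)$ have degree $d\ge2$, and let $\alpha,\beta\in\PP^1(K)$. Suppose that $f$ has an odd wandering critical orbit and that the backward orbit of $\alpha$ is infinite. Then there is a finite union of irreducible curves in $\PP^1\times\PP^1$, each periodic under $(f,g)$ and dominating both factors, that contains the graph of every $K$-isomorphism $T(f,\alpha)\to T(g,\beta)$.
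\end{theorem}

The theorem is unconditional. It assumes nothing about the reductions of $f$, the irreducibility of its iterates, or the size of their Galois groups.

For polynomials we obtain a necessary and sufficient condition. Following \cite{pt}, call a periodic curve {\em balanced} if it has an equation $A(x)=B(y)$ with $A,B$ polynomials of degrees prime to $d$. Call a point of it a {\em center} if $A'(x)B'(y)$ vanishes there. A polynomial is {\em non-special} if it is not conjugate to $x^d$ or to plus or minus a Chebyshev polynomial.

\begin{theorem}\label{maintwo}
Let $f,g\in K[x]$ be non-special polynomials of degree $d\ge2$, suppose that $f$ has an odd wandering critical orbit, and let $\alpha,\beta\in K$. Then $T(f,\alpha)$ and $T(g,\beta)$ are isomorphic over some finite extension of $K$ if and only if $(\alpha,\beta)$ lies on a balanced periodic curve and is not its center.
\end{theorem}

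The ``if'' part is \cite[Theorem 0.1]{pt}. The ``only if'' part answers that direction of \cite[Question 0.4]{pt} for these maps.

In degree two, much less than an isomorphism of trees is needed. Let $K_\infty(f,\alpha)$ be the field generated over $K$ by $T(f,\alpha)$. Call $(f,\alpha)$ {\em stable} if $f^n-\alpha$ is irreducible over $K$ for all $n$, and call $f$ stable if $(f,0)$ is.

\begin{theorem}\label{mainthree}
Let $f,g\in K[x]$ be critically infinite quadratic polynomials, with $(f,\alpha)$ and $(g,\beta)$ stable. Suppose that $L\cdot K_\infty(f,\alpha)=L\cdot K_\infty(g,\beta)$ for some finite extension $L/K$. Then there is a linear $\lambda\in K[x]$ with $g=\lambda\circ f\circ\lambda^{-1}$ and $\beta=\lambda(\alpha)$.
\end{theorem}

\begin{corollary}\label{primes}
Let $f\ne g$ be monic quadratic polynomials in $\Z[x]$ that are stable and critically infinite. Then for all sufficiently large $n$, the primes lying in exactly one of $\mathcal P(f^n)$ and $\mathcal P(g^n)$ have positive density.
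\end{corollary}

These results have limits. Theorem \ref{mainone} does not cover postcritically finite maps, or maps such as $x^3+c$ whose wandering critical classes are all even; the conditional theorem of Peng and Tucker does cover polynomials of the second kind. Nor do we prove the conjectures on zero density and eventual stability made in \cite{jones}.

The proof of Theorem \ref{mainone} starts, as does \cite{jones}, from the discriminants of the iterates. A $K$-isomorphism forces a certain product $r_k(v,\varphi v)$, formed from the $k$th points of the critical orbits, to be a square in $K(v)$. Modulo a fixed prime $\p$ the critical orbits are finite, so $r_{k+\ell}\equiv r_k$ for some $\ell$. Thus $r_kr_{k+\ell}$ has a global square root and also an obvious square root modulo $\p$, and the two differ by a sign. These signs are constructed in Section \ref{signs}. In Section \ref{equi} we show that they are equidistributed unless an algebraic relation holds. On the other hand, two vertices conjugate over $K_\p$ carry the same signs. In Section \ref{isog} we conclude that, in the absence of an algebraic relation, the local degree at $\p$ almost surely stops growing along a random branch of the tree, which is impossible. Section \ref{poly} contains the proof of Theorem \ref{maintwo}, and Section \ref{field} those of Theorem \ref{mainthree} and Corollary \ref{primes}.

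Equidistribution of small points at a good prime \cite{yuan} was used by Xie and Yang \cite{xy} to reprove Faltings' theorem, and by Ji, Song and Xie \cite{jsx} to classify abelian backward orbits. We need a rate of equidistribution, which we obtain directly from a $p$-adic determinant argument in the style of Heath-Brown \cite{hb}. It uses sections built from iterates, an idea of Baker \cite{baker} developed by Looper \cite{looper} and Yap \cite{yap}. Complex dynamics enters only in the last step, through the dynamical Bogomolov theorem of Ghioca, Nguyen and Ye \cite{gny}.

\section{Discriminants and Signs at a Good Prime}\label{signs}

A point is {\em postcritical} for $f$ if it equals $f^k(\gamma)$ for a critical point $\gamma$ and some $k\ge1$. Until the last paragraph of Section \ref{isog}, we assume the hypotheses of Theorem \ref{mainone}, and also that neither $\alpha$ nor $\beta$ is periodic or postcritical. Both trees are then complete $d$-ary trees whose vertices are distinct points. We let $\varphi$ be a $K$-isomorphism between them. {\em No constant below depends on $\varphi$ or on a choice of vertex.}

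Let $h$ be the absolute logarithmic Weil height and $\hat h_f=h+O(1)$ the canonical height. A vertex $v$ of level $m$ has $\hat h_f(v)=d^{-m}\hat h_f(\alpha)$, so the vertices of both trees have bounded height.

We may enlarge $K$, and we may conjugate $f$ and $g$ separately. So we assume that $\infty$ is neither postcritical nor a vertex for either map. We also assume that the critical points, and the geometric components of the curves $f(x_1)=f(x_2)$ and $g(y_1)=g(y_2)$, are defined over $K$.

Choose homogeneous lifts $F,G:K^2\to K^2$ of $f,g$, and a lift $\tilde\gamma\in K^2$ of each critical point. Write $F^k(\tilde\gamma)=(a_{k,\gamma},b_{k,\gamma})$, and for $k\ge1$ put
$$q^f_k(x)=\prod_\gamma(b_{k,\gamma}x-a_{k,\gamma})^{e_\gamma-1},\qquad r_k(x,y)=q^f_k(x)\,q^g_k(y),$$
with $q^g_k$ defined in the same way from $G$. The polynomials $q^f_k,q^g_k$ have degree $2d-2$, and their coefficients have height $O(d^k)$.

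Let $S$ be a finite set of places containing the archimedean ones and those of residue characteristic at most $d$. Take it so large that, outside $S$, the lifts $F,G$ are integral with unit resultant and the vectors $\tilde\gamma$ are primitive. We enlarge $K$ once more, by adjoining the square roots of its $S$-units, and replace $S$ by the set of places above it.

\begin{lemma}\label{square}
For every vertex $v$ and every $k\ge1$, the number $r_k(v,\varphi v)$ is a nonzero square in $K(v)$.
\end{lemma}

\Pf (For the discriminant formula, cf.\ \cite[Section 2]{jones} and \cite{ch}.) Let $\Delta^f_k(x)$ be the discriminant of the binary form $(F^k)_0-x(F^k)_1$, with $\Delta^f_0=1$. Its order of vanishing at $a$ is the total multiplicity of the critical points of $f^k$ above $a$. The chain rule for $f^k=f^{k-1}\circ f$ therefore gives
$$\Delta^f_k=\lambda_k(\Delta^f_{k-1})^dq^f_k,$$
where $\lambda_k$ is a nonzero constant in the field we had before the last enlargement. At a prime outside $S$, the reduction of $f^k$ is separable of degree $d^k$. So $\Delta^f_k$ is integral there with nonzero reduction, as are $\Delta^f_{k-1}$ and $q^f_k$. By Gauss's lemma $\lambda_k$ is an $S$-unit of that field, hence a square in $K$. The same holds for $g$.

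We have $K(v)=K(\varphi v)$, and $\varphi$ identifies the actions of $\Gal(\Kb/K(v))$ on $f^{-k}(v)$ and $g^{-k}(\varphi v)$. These actions thus have the same sign character, so $\Delta^f_k(v)\Delta^g_k(\varphi v)$ is a nonzero square in $K(v)$. Comparing $k$ with $k-1$ proves the lemma. \done

\begin{lemma}\label{prime}
There is a prime $\p\notin S$ modulo which neither $\alpha$ nor $\beta$ is periodic.
\end{lemma}

\Pf (Cf.\ \cite{bghkst}.) We first find $\p_0\notin S$ modulo which $\alpha$ is not periodic. If $\alpha$ has finite orbit, almost every prime will do. Otherwise, choose a periodic point $a$ with infinite backward orbit. By Silverman's theorem on integral points in orbits \cite{silverman}, the orbit of $\alpha$ meets $a$ modulo infinitely many primes of $K(a)$. Modulo all but finitely many of these, $\alpha$ is not in the cycle of $a$, and so is not periodic.

For some $n$, then, $\alpha$ has no $n$th preimage over the residue field of $\p_0$. Hence a Frobenius element at $\p_0$ fixes no vertex of level $n$ in $T(f,\alpha)$, and so none in $T(g,\beta)$. By Chebotarev's theorem there is a prime $\p\notin S$ whose Frobenius has the same property, and modulo which the vertices of level $n$ in each tree are distinct. Neither $\alpha$ nor $\beta$ has an $n$th preimage over the residue field of $\p$, so neither is periodic there. \done

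Fix such a $\p$, a uniformizer $\pi\in K$, and an embedding $\Kb\subset\overline{K_\p}$. Let $\ord$ be the valuation with $\ord\pi=1$, let $\mathfrak m$ be its maximal ideal, and let $\GK_\p\subset\GK$ be the decomposition group. Lemma \ref{prime} shows that
\begin{equation}\label{distinct}
\text{in each tree, vertices of different levels have different reductions.}
\end{equation}
So there is $m_0$ such that no vertex of level at least $m_0$ reduces to a point defined over the residue field of $\p$. For such a vertex, $v$ and $\varphi v$ are integral and every $r_k(v,\varphi v)$ is a unit.

The vectors $F^k(\tilde\gamma)$ and $G^k(\tilde\gamma)$ are eventually periodic modulo $\p$. Hence there are $k_0,\ell\ge1$ such that, coefficient by coefficient,
\begin{equation}\label{period}
r_{k+\ell}\equiv r_k \pmod \pi\qquad(k\ge k_0).
\end{equation}
We take $k_0$ so large that colliding critical points of $f$ have the same image under $f^{k_0}$.

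For $k\ge k_0$ and $v$ of level at least $m_0$, use Lemma \ref{square} to choose $w_k(v)\in K(v)$ with
$$w_k(v)^2=r_k(v,\varphi v)\,r_{k+\ell}(v,\varphi v).$$
By making one choice in each Galois orbit, we arrange that $w_k(\sigma v)=\sigma w_k(v)$ for all $\sigma\in\GK$. Since $\p$ is odd, \eqref{period} gives a unique $s_k(v)\in\{\pm1\}$ with
$$w_k(v)\equiv s_k(v)\,r_k(v,\varphi v)\pmod{\mathfrak m}.$$
The decomposition group preserves $\mathfrak m$, and therefore
\begin{equation}\label{local}
s_k(\sigma v)=s_k(v)\qquad\text{for all }\sigma\in\GK_\p .
\end{equation}

\section{Equidistribution of Signs}\label{equi}

The value of a monomial of degree $L$ at a vertex may have height of order $L$. The next lemma supplies a spanning set for which $L$ is replaced by $\log L$.

\begin{lemma}\label{span}
For each $L\ge0$ there are integers $n_0,\dots,n_j$ in $[0,2d-2]$, depending only on $L$ and $d$ and with $d^j\le\max(L,1)$, such that the binary forms of degree $L$ are spanned by the products $\prod_{i=0}^jM_i\circ F^i$, where $M_i$ is a monomial of degree $n_i$. The same holds for $G$.
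\end{lemma}

\Pf This is clear for $L\le2d-2$. Otherwise write $L=ad+n_0$ with $a\ge1$ and $d-1\le n_0\le2d-2$. The components $F_0,F_1$ of $F$ are coprime, so they generate an ideal containing every form of degree at least $2d-1$. Using this $a$ times, we write any form of degree $L$ as a sum of terms $M_0\cdot(H\circ F)$, with $M_0$ a monomial of degree $n_0$ and $H$ a form of degree $a$. Now apply induction to $H$. \done

Integrals over $\GK$ are taken with respect to the Haar probability measure.

\begin{proposition}\label{det}
For each integer $e\ge1$ there is $X_0$ with the following property. Let $v,v'$ be vertices of level $m\ge m_0$, put $z=(v,v',\varphi v,\varphi v')$, and let $X\ge X_0$ be an integer with $X^6\le d^m$. Let $Q,R\in K[x_1,x_2,y_1,y_2]$ have $\p$-integral coefficients, and suppose that
\begin{enumerate}
\item $Q$ and $R^2$ have degree at most $e$ in each variable, and $Q\equiv R^2\bmod\pi$;
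\item $R(\sigma z)$ is a unit for every $\sigma\in\GK$;
\item $Q(z)=w^2$ for some $w\in K(z)$ with $h(w)\le X$.
\end{enumerate}
Define $s(\sigma)\in\{\pm1\}$ by $\sigma w\equiv s(\sigma)R(\sigma z)\bmod\mathfrak m$. If $\left|\int s(\sigma)\,d\sigma\right|\ge1/X$, then $w=A(z)/B(z)$ for some polynomials $A,B$ over $K$ of degree at most $X^6$ in each variable, with $B(z)\neq0$.
\end{proposition}

\Pf Replacing $w$ by $-w$ if necessary, assume $\int s\ge1/X$. Let $V_L\subset K(z)$ be the space of values at $z$ of the polynomials over $K$ of degree at most $L$ in each variable. Its dimension $H(L)$ satisfies $1\le H(L)\le(L+1)^4$. Put $t=X^3$. For large $X$ we have $(1+1/(2X))^{X^2}>(2eX^5+1)^4$. So some $L=2eti$ with $0\le i<X^2$ satisfies
\begin{equation}\label{slow}
H(L+2et)\le\Bigl(1+\frac1{2X}\Bigr)H(L).
\end{equation}
As $L\le X^6$, it suffices to show that $V_L\cap wV_L\ne0$. Suppose not, and write $H=H(L)$.

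Apply Lemma \ref{span} in each of the four variables, using $F$ for the first two and $G$ for the last two. This gives products whose values span $V_L$, and among these values we choose a basis $a_1,\dots,a_H$. List the $a_i$ and $wa_i$ as $b_1,\dots,b_{2H}$. They are linearly independent over $K$, so there are $\sigma_1,\dots,\sigma_{2H}\in\GK$ with
$$\Theta=\det(\sigma_jb_i)_{j,i}\ne0.$$
All conjugates of the $b_i$ are integral at $\mathfrak m$. We will contradict the product formula for $\Theta$.

{\em The places above $\p$.} If $s(\sigma)=1$, then $\sigma w/R(\sigma z)$ is the square root of $Q(\sigma z)/R(\sigma z)^2$ given by the binomial series. Thus
$$R(\sigma z)^{2t}\,\sigma w\equiv Y(\sigma z)\pmod{\pi^t},\qquad Y=\sum_{i<t}\binom{1/2}{i}(Q-R^2)^iR^{2t+1-2i}.$$
Both $Y$ and $R^{2t}$ are $\p$-integral of degree at most $2et$ in each variable. Hence there are $c_1,\dots,c_{2H}\in V_{L+2et}$ such that $R(\sigma z)^{2t}\sigma b_i\equiv\sigma c_i\bmod\pi^t$ whenever $s(\sigma)=1$.

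For $\tau\in\GK$, let $n(\tau)$ be the number of $j$ with $s(\tau\sigma_j)=1$. After multiplication by units, the corresponding $n(\tau)$ rows of $(\tau\sigma_jb_i)$ are congruent modulo $\pi^t$ to an integral matrix of rank at most $H(L+2et)$. Invertible row operations over the valuation ring make all but at most $H(L+2et)$ of these rows divisible by $\pi^t$. Therefore
$$\ord(\tau\Theta)\ge t\bigl(n(\tau)-H(L+2et)\bigr).$$
The average of $n(\tau)$ is $H(1+\int s)\ge H(1+1/X)$, and so \eqref{slow} gives
\begin{equation}\label{gain}
\int\ord(\tau\Theta)\,d\tau\ge\frac{tH}{2X}=\frac{HX^2}2 .
\end{equation}

{\em The other places.} Work in the Galois closure of $K(z)$, with absolute values $\|\cdot\|_u$ normalized so that the product formula holds and $h(x)=\sum_u\log\max(1,\|x\|_u)$. Use the maximum norm on vectors, and put
$$\Lambda_u(\sigma)=\log\max(1,\|\sigma w\|_u)+\sum_\zeta\sum_i n_i\log\|F^i(\zeta,1)\|_u .$$
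Here the $n_i$ come from Lemma \ref{span}, $\zeta$ runs over the four coordinates of $\sigma z$, and $F$ is replaced by $G$ for the last two. Then $\log\|\sigma b\|_u\le\Lambda_u(\sigma)$ for each $b$ among the $b_i$. By good reduction, $\Lambda_u(\sigma)=0$ when $u\mid\p$.

The indices $i$ in this sum satisfy $d^i\le X^6\le d^m$. So $F^i(\zeta,1)$ represents a vertex, and $\sum_u\log\|F^i(\zeta,1)\|_u$ is its height, which is bounded. It follows that $\sum_{u\nmid\p}\Lambda_u(\sigma)\le X+O(\log X)$. Expanding the determinant, we find for large $X$ that
$$\sum_{u\nmid\p}\log\|\Theta\|_u\le2H\bigl(\log(2H)+X+O(\log X)\bigr)\le4HX .$$
On the other hand, \eqref{gain} says that
$$\sum_{u\mid\p}\log\|\Theta\|_u\le-\frac{\log N\p}{[K:\Q]}\cdot\frac{HX^2}2 .$$
For large $X$ the sum of the two is negative, a contradiction. \done

\section{The Isogeny Theorem}\label{isog}

Call a vertex $v\ne\alpha$ a {\em jump} if $K_\p(v)\ne K_\p(f(v))$. The main step is to show that jumps are rare away from finitely many curves.

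\begin{proposition}\label{jumps}
There are a finite set $\mathcal C$ of curves in $\PP^1\times\PP^1$ and a constant $C$ with the following property. If $D=[K(v):K]\ge C$ and $(v,\varphi v)$ lies on no member of $\mathcal C$, then the proportion of jumps among the conjugates of $v$ is at most $C/(\log D)^2$.
\end{proposition}

We first record two facts about critical orbits. For a set $J$ of between one and four integers, all at least $k_0$, put
$$U_J(x)=\prod_{k\in J}q^f_k(x)q^f_{k+\ell}(x),\qquad W_J(y)=\prod_{k\in J}q^g_k(y)q^g_{k+\ell}(y).$$
These have even degree at most $e:=16(d-1)$. Let $O^f_J$ and $O^g_J$ be the sets of points of $\PP^1$ at which $U_J$ and $W_J$, respectively, have odd order. Each consists of at most $e$ postcritical points.

\begin{lemma}\label{crit}
\begin{enumerate}
\item[(a)] If $\max J$ is large, then $O^f_J$ contains a point $a$ with $h(a)\gg d^{\max J}$.
\item[(b)] If $a$ is postcritical for $f$ and $h(a)$ is large, then $f(a)$ is not a critical value, and no other preimage of $f(a)$ is postcritical. The same holds for $g$.
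\end{enumerate}
\end{lemma}

\Pf (a) Among the critical points in odd classes, choose $\gamma$ with $\hat h_f(\gamma)$ maximal. By hypothesis $\hat h_f(\gamma)>0$. Put $k^*=\ell+\max J$ and $a=f^{k^*}(\gamma)$. The even classes contribute an even number to the order of $U_J$ at $a$. If $\gamma'$ is in an odd class and $f^i(\gamma')=a$ with $i\le k^*$, then comparing canonical heights gives $i=k^*$, so $\gamma'$ collides with $\gamma$. The factor $q^f_{k^*}$ occurs once in $U_J$, and so the order is odd.

(b) The first assertion is clear. For the second, $f$ is injective on an infinite orbit, and two infinite orbits that meet differ in only finitely many points. So only finitely many pairs of distinct postcritical points have the same image. \done

{\noindent\bf Proof of Proposition \ref{jumps}:} Put $N=\lfloor(\log_dD)/700\rfloor$. The level $m$ of $v$ satisfies $d^m\ge D\ge d^{700N}$, and we may assume that $N$ is large.

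A {\em test} is a pair $(v',J)$, where $v'\ne v$ satisfies $f(v')=f(v)$ and $J$ is as above. Call it {\em biased} if
$$\Bigl|\int\prod_{k\in J}s_k(\sigma v)s_k(\sigma v')\,d\sigma\Bigr|>N^{-2}.$$

{\em Step 1: without bias there are few jumps.} Let $I$ be a set of $N$ integers, all at least $k_0$, such that no test with $J\subset I$ is biased. For each $v'$, expanding the fourth power gives
$$\int\Bigl(\sum_{k\in I}s_k(\sigma v)s_k(\sigma v')\Bigr)^4d\sigma\le3N^2+N^4\cdot N^{-2}=4N^2 .$$
So the inner sum equals $N$ with probability at most $4/N^2$. If $\sigma v$ is a jump, then it is $\GK_\p$-conjugate to $\sigma v'$ for some $v'$, and by \eqref{local} the inner sum for that $v'$ equals $N$. The proportion of jumps is therefore at most $4d/N^2$, as required.

We may thus assume that there is a biased test with $J\subset(N,2N]$, and another with $J\subset(100N,101N]$. We will show that $(v,\varphi v)$ then lies on a curve over $K$ of bounded degree and bounded height. There are finitely many such curves, and we take them for $\mathcal C$.

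{\em Step 2: bias gives an equation.} Consider either test, and let $j=2$ or $j=101$ accordingly. Apply Proposition \ref{det} with $X=d^{(j+1)N}$, $z=(v,v',\varphi v,\varphi v')$ and
\begin{gather*}
Q=U_J(x_1)U_J(x_2)W_J(y_1)W_J(y_2),\\
R=\prod_{k\in J}r_k(x_1,y_1)r_k(x_2,y_2),\qquad w=\prod_{k\in J}w_k(v)w_k(v').
\end{gather*}
Its hypotheses hold, since $h(w)\ll d^{jN}$, $X\ge N^2$ and $X^6\le d^{612N}\le d^m$. We obtain a polynomial $\Psi=A^2-QB^2$ over $K$, of degree $O(X^6)$, with $\Psi(z)=0$ and $B(z)\ne0$.

The point $z$ lies on a surface $\Sigma\subset(\PP^1)^4$ that is the product of a non-diagonal component of $f(x_1)=f(x_2)$ and a non-diagonal component of $g(y_1)=g(y_2)$. There are finitely many such surfaces, and they are geometrically irreducible and defined over $K$. The projection $\rho=(x_1,y_1):\Sigma\to\PP^1\times\PP^1$ is finite. If $f(a)$ and $g(b)$ are not critical values, then $\rho$ is \'etale over $(a,b)$, and $x_2\ne x_1$ and $y_2\ne y_1$ at the points above it.

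{\em Step 3: the first test gives a curve.} Take $a\in O^f_J$ as in Lemma \ref{crit}(a). Along a component of the curve $x_1=a$ on $\Sigma$, the function $x_1-a$ is a local parameter, and $x_2\notin O^f_J$ by Lemma \ref{crit}(b). So $Q$ has odd order there, and is not a square in the function field of $\Sigma$. Since $B(z)\ne0$, it follows that $\Psi$ does not vanish identically on $\Sigma$. Projecting its zero locus by $\rho$ gives a curve over $K$ of degree $O(d^{18N})$ through $(v,\varphi v)$. So there is an irreducible $P\in K[x,y]$ with
$$P(v,\varphi v)=0,\qquad\delta:=\deg P\le d^{19N}.$$

Both $v$ and $\varphi v$ have degree $D>\delta^2$. Hence no factor of $P$ over $\Kb$ involves only one variable. Also, by B\'ezout's theorem, $P$ is up to scalars the only polynomial of degree at most $\delta$ vanishing at all conjugates of $(v,\varphi v)$. These vanishing conditions are linear equations of height $O(\delta)$ in $O(\delta^2)$ unknowns. By Cramer's rule the projective height of $P$ satisfies
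\begin{equation}\label{hP}
h(P)\ll\delta^3 .
\end{equation}
The resultant of $P$ and $\partial P/\partial y$ with respect to $y$ is a nonzero polynomial in $x$ of degree $O(\delta^2)$ and height $O(\delta^4)$. Its roots therefore have height $O(d^{76N})$. Thus
\begin{equation}\label{sep}
\text{if $h(a)\ge d^{80N}$, then $P(a,y)$ has $\deg_yP$ distinct roots,}
\end{equation}
and likewise with $x$ and $y$ exchanged.

{\em Step 4: the second test bounds its degree.} Now let $J,z,\Sigma,Q,\Psi$ refer to the second test. Let $\mathcal Y$ be a $K$-irreducible component, through $z$, of the curve $P(x_1,y_1)=0$ on $\Sigma$. It has degree $O(\delta)$, and $\rho$ maps it onto the curve $P=0$. It contains at least $D$ zeros of $\Psi$, namely the conjugates of $z$. Since $\delta\deg\Psi\ll d^{631N}$, B\'ezout's theorem shows that $\Psi$ vanishes on $\mathcal Y$. As $B(z)Q(z)\neq0$, the function $Q$ is a nonzero square on each geometric component of $\mathcal Y$.

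We claim that
\begin{equation}\label{claim}
\begin{gathered}
\text{if $a\in O^f_J$, $h(a)\ge d^{80N}$ and $P(a,b)=0$, then}\\
\text{$g(b)$ is a critical value of $g$ or belongs to $g(O^g_J)$.}
\end{gathered}
\end{equation}
Suppose not, and choose a point of $\mathcal Y$ above $(a,b)$. By \eqref{sep}, the curve $P=0$ is smooth at $(a,b)$ with local parameter $x-a$. The map $\rho$ is \'etale over $(a,b)$, so $\mathcal Y$ is smooth at our point, with local parameter $x_1-a$. There $x_2\notin O^f_J$ by Lemma \ref{crit}(b), and $y_1,y_2\notin O^g_J$ because $g(y_1)=g(y_2)=g(b)$. So $Q$ has odd order at this point, a contradiction. The same argument proves \eqref{claim} with the roles of $f$ and $g$ exchanged.

By Lemma \ref{crit}(a) there is $a\in O^f_J$ with $h(a)\gg d^{100N}$. From \eqref{sep} and \eqref{claim} we get
$$\deg_yP\le d(2d-2+e).$$
Choose $b$ with $P(a,b)=0$. Then $a$ is a root of the nonzero polynomial $P(x,b)$, so $h(a)\le h(P)+\delta h(b)+O(\delta)$. This gives $h(b)\gg d^{81N}$, and in particular $g(b)$ is not a critical value. By \eqref{claim}, $g(b)=g(b')$ for some $b'\in O^g_J$, and $h(b')=h(b)+O(1)\ge d^{80N}$. Applying the exchanged forms of \eqref{sep} and \eqref{claim} to $b'$ gives the same bound for $\deg_xP$. Thus $\delta$ is bounded, and by \eqref{hP} so is $h(P)$. \done

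We use the following case of the dynamical Bogomolov conjecture.

\begin{theorem}[{\cite[Theorem 1.1]{gny}}]\label{bog}
Let $f,g\in\overline\Q(x)$ have the same degree $d\ge2$, and suppose that $f$ is not conjugate to $x^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Latt\`es map. Let $C\subset\PP^1\times\PP^1$ be an irreducible curve over $\overline\Q$ dominating both factors. If $C$ contains a sequence of distinct points $(x_n,y_n)$ with $\hat h_f(x_n)+\hat h_g(y_n)\to0$, then $C$ is preperiodic under $(f,g)$.
\end{theorem}

The excluded maps are postcritically finite, so the theorem applies to our $f$.

\smallskip

{\noindent\bf Proof of Theorem \ref{mainone}:} Let $(v_m)_{m\ge0}$ be an {\em end} of $T(f,\alpha)$, that is, a sequence with $v_0=\alpha$ and $f(v_m)=v_{m-1}$. Put $D_m=[K(v_m):K]$. The $v_m$ are distinct and of bounded height, so $D_m\to\infty$.

Suppose that only finitely many of the points $(v_m,\varphi v_m)$ lie on members of $\mathcal C$. If $D_m=D_{m-1}$, then no conjugate of $v_m$ is a jump. At the $i$th index $m$ with $D_m\ne D_{m-1}$ we have $D_m\ge2^i$. By Proposition \ref{jumps}, the probability that $\sigma v_m$ is a jump is then $O(i^{-2})$. These probabilities have finite sum, so for almost every $\sigma\in\GK$ only finitely many of the $\sigma v_m$ are jumps. For such a $\sigma$, all the $\sigma v_m$ lie in one finite extension of $K_\p$. They then have only finitely many reductions, contradicting \eqref{distinct}.

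Hence some geometric component $C$ of a member of $\mathcal C$ contains $(v_m,\varphi v_m)$ for infinitely many $m$. It dominates both factors, and by Theorem \ref{bog} it is preperiodic. For each $n$, the point $(v_n,\varphi v_n)$ lies on $(f,g)^{m-n}(C)$ for arbitrarily large $m$, and hence on a periodic curve in the orbit of $C$. Every vertex lies on an end, and $\mathcal C$ is finite and independent of $\varphi$. This proves the theorem when $\alpha$ and $\beta$ are neither periodic nor postcritical.

In general, call a vertex {\em ordinary} if it is neither periodic nor postcritical. Equivalently, the tree above it is complete $d$-ary and has no end along which the degrees over $K$ are bounded. So $\varphi v$ is ordinary exactly when $v$ is. In each tree the non-ordinary vertices represent only finitely many points, since they have bounded height and degree. Hence only finitely many pairs of points $(u,\varphi u)$ occur with $u$ a minimal ordinary vertex. Apply the case already proved to each such pair, over the field $K(u)$. This gives a finite union of periodic curves, which we may take to be invariant under $(f,g)$, containing $(v,\varphi v)$ for every ordinary $v$. As $\alpha$ has infinite backward orbit, so does every vertex. Each vertex therefore has an ordinary vertex above it, and the union contains the whole graph. \done

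\section{Results for Polynomials}\label{poly}

In this section $f$ and $g$ are polynomials, $f$ has an odd wandering critical orbit, and $\alpha,\beta\in K$. The backward orbit of $\alpha$ is infinite because $f$ is not conjugate to $x^d$. Write $\Phi=(f,g)$. Given a $K$-isomorphism $\varphi$, let $Z$ be the union of the one-dimensional geometric components of the Zariski closure of its graph.

\begin{lemma}\label{curves}
The graph of $\varphi$ lies in $Z$, and $\Phi$ permutes the components of $Z$. Each component $C$ has genus zero and a single place at infinity. The map $C\to\Phi(C)$ has degree $d$, and its generic fiber maps bijectively to a fiber of $f$ and to a fiber of $g$. The degrees of the functions $x$ and $y$ on $C$ are prime to $d$.
\end{lemma}

\Pf By Theorem \ref{mainone}, the components of $Z$ are periodic and dominate both factors, and all but finitely many points of the graph lie in $Z$. We have $\Phi(Z)\subset Z$, so $\Phi$ permutes the components. Each point of the graph is an iterated image of infinitely many others, and so lies in $Z$.

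Take a point $(v,\varphi v)$ that lies on $\Phi(C)$ and on no other component, with $v$ not a critical value. There are infinitely many such points. The $d$ points of the graph directly above it must lie on $C$. They have distinct $x$-coordinates and distinct $y$-coordinates. So $C\to\Phi(C)$ has degree at least $d$. If $C$ has period $r$, then $\Phi^r:C\to C$ has degree $d^r$, because $x\circ\Phi^r=f^r\circ x$. Every map in the cycle therefore has degree exactly $d$, and the assertion about fibers follows.

On the normalization of $C$, let $\Pi$ be the set of points where $x$ or $y$ has a pole. It is finite, nonempty and totally invariant under $\Phi^r$. By the Riemann--Hurwitz formula, $C$ has genus zero and $\#\Pi\le2$. If $\#\Pi=2$, then $\Phi^r$ is ramified only on $\Pi$. The critical values of all the maps $f^{rk}\circ x=x\circ\Phi^{rk}$ then lie in one finite set, and $f$ is postcritically finite, which it is not. So $\#\Pi=1$.

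Finally, $C$ is birational to the fiber product of $x:\Phi(C)\to\PP^1$ and $f$. If $x$ has degree $n$ on $\Phi(C)$, this fiber product has $\gcd(n,d)$ places at infinity. So $\gcd(n,d)=1$. The same argument applies to $y$, and every component has the form $\Phi(C)$. \done

{\noindent\bf Proof of Theorem \ref{maintwo}:} Sufficiency is \cite[Theorem 0.1]{pt}, applied over a field of definition of the curve. For necessity, enlarge $K$ so that there is a $K$-isomorphism, and let $C$ be a component of $Z$ through $(\alpha,\beta)$, of period $r$. By a theorem of Pakovich \cite[Theorem 1.4]{pak}, $C$ has an equation $A(x)=B(y)$, where the degrees $a=\deg A$ and $b=\deg B$ are coprime and
$$A\circ f^r=p\circ A,\qquad B\circ g^r=p\circ B$$
for some polynomial $p$. By Lemma \ref{curves}, $a$ and $b$ are prime to $d$, so $C$ is balanced.

Suppose that $(\alpha,\beta)$ is a center. Then $a$ and $b$ are not both $1$, so $a\ne b$. By \cite[Proposition 1.6 and Corollary 1.8]{pt}, the point $(\alpha,\beta)$ is fixed by $\Phi$. Moreover, with $t=A(\alpha)=B(\beta)$, the polynomials $A-t$ and $B-t$ are constant multiples of $(x-\alpha)^a$ and $(y-\beta)^b$. Thus $p(t)=t$. If $t$ has $n$ other preimages under $p$, then $\#f^{-r}(\alpha)=1+an$ and $\#g^{-r}(\beta)=1+bn$. We have $n\ge1$, since $\alpha$ has infinite backward orbit. So the trees have different numbers of vertices at level $r$, a contradiction. \done

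In degree two there are no isomorphisms other than the obvious ones.

\begin{proposition}\label{quad}
Let $f=x^2+c$ and $g=x^2+c'$ be critically infinite. If $T(f,\alpha)$ and $T(g,\beta)$ are $K$-isomorphic, then $c=c'$ and $\alpha=\beta$.
\end{proposition}

\Pf By Lemma \ref{curves}, the affine part of each component $C$ of $Z$ has normalization $\mathbb A^1$, on which $x$ is a polynomial. The map $C\to\Phi(C)$ is a quadratic polynomial, and its involution is $(x,y)\mapsto(-x,-y)$. The corresponding extension of function fields is generated by $\sqrt{x-c}$ and is ramified at exactly one finite place. So on every component, $x-c$ has exactly one zero of odd order. By the involution, so does $x+c$.

The function $x-f(c)$ on $\Phi(C)$ pulls back to $(x-c)(x+c)$. This has exactly two zeros of odd order, and does not vanish at the ramification point, where $x=0$. So $x-f(c)$ also has exactly one zero of odd order on every component.

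The values $c,-c,f(c)$ are distinct because $c\ne0,-2$. If $x$ has degree $n$ on $C$, each of them has at most $(n+1)/2$ preimages. Counting zeros of the derivative gives $3(n-1)/2\le n-1$, so $n=1$. Likewise $y$ has degree $1$. Thus $C$ is a line stable under the involution, say $y=\lambda x$ with $\lambda\ne0$. Its image is the line $y-c'=\lambda^2(x-c)$, which also passes through the origin, so $\lambda^2=c'/c$. Every component is an image, and therefore has slope $c'/c$. Hence $\lambda=\lambda^2$, so $c=c'$ and $Z$ is the diagonal. \done

The parity hypothesis was used only to find a point of odd order in Lemma \ref{crit}(a). It is needed there because discriminants detect only the sign of a permutation. In line with \cite[Question 0.4]{pt}, we expect that it can be dropped.

\begin{conjecture}
Theorem \ref{mainone} holds for every $f$ that is not conjugate to a power map, to plus or minus a Chebyshev polynomial, or to a Latt\`es map.
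\end{conjecture}

\section{Recovering a Quadratic Polynomial from Its Prime Divisors}\label{field}

Every quadratic polynomial over $K$ is conjugate over $K$ to one of the form $x^2+c$. In this section $f=x^2+c$ is critically infinite, $(f,\alpha)$ is stable, and $c_k=f^k(0)$. Stability implies that $\alpha$ is neither periodic nor postcritical. Let $\partial T$ be the space of ends of $T=T(f,\alpha)$, with its uniform probability measure $\mu$, and let $[v]$ be the set of ends through $v$.

Our aim is to recover $\partial T$ from the Galois group. We use Rubin's theorem, which was applied to groups acting on rooted trees by Lavreniuk and Nekrashevych \cite{ln}. An action of a group $\Gamma$ on a space is {\em locally dense} if, for each open set $U$ and each $\xi\in U$, the closure of the orbit of $\xi$ under the elements supported in $U$ is a neighborhood of $\xi$.

\begin{theorem}[{\cite[Corollary 3.5]{rubin}; see also \cite{bem}}]\label{rubin}
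If a group acts faithfully and locally densely on two locally compact Hausdorff spaces without isolated points, then there is an equivariant homeomorphism between them.
\end{theorem}

The next two lemmas verify local density. Both use Siegel's theorem in the manner of \cite{jones}: for a vertex $u$ and $a\ne0$, the genus one curve $ay^2=f^2(x)-u$ has only finitely many points over a given number field with $x$ among the $c_k$.

\begin{lemma}\label{chain}
Let $L/K$ be finite. There is $m_1$ such that, for every end $\xi=(v_n)$ and every $m\ge m_1$, we have $[L(v_{m+1}):L(v_m)]=2$, and the only fields between $L(v_m)$ and $L(\xi):=\bigcup_nL(v_n)$ are $L(\xi)$ and the $L(v_n)$ with $n\ge m$.
\end{lemma}

\Pf The number of Galois orbits over $L$ on level $n$ is nondecreasing and at most $[L:K]$. So it is constant from some level $m_2$ on, and from there on each step has degree $2$. The norm of $c_i-v$ from $L(v)$ to $L(f(v))$ is then $c_{i+1}-f(v)$. Hence, if $c_2-v_n$ is a square in $L(v_n)$, then $c_{n-m_2+2}-v_{m_2}$ is a square in $L(v_{m_2})$. By Siegel's theorem there is $m_1\ge m_2$, independent of $\xi$, such that this does not happen for $n\ge m_1$.

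For $n\ge m_1$ the extension $L(v_{n+2})/L(v_n)$ is not biquadratic. Otherwise $v_{n+2}^2=v_{n+1}-c$ would be an element of $L(v_n)$ times a square of $L(v_{n+1})$, and its norm $c_2-v_n$ would be a square.

Let $m\ge m_1$, and suppose that $M\subset L(\xi)$ is a quadratic extension of $L(v_m)$ other than $L(v_{m+1})$. If $j$ is minimal with $M\subset L(v_j)$, then $j\ge m+2$ and $L(v_j)/L(v_{j-2})$ is biquadratic. So there is no such $M$. Every proper extension of $L(v_m)$ inside $L(\xi)$ contains a quadratic one, because its Galois closure is pro-$2$. It therefore contains $L(v_{m+1})$, and the lemma follows by induction. \done

\begin{lemma}\label{rigid}
Let $\Gamma=\Gal(K_\infty(f,\alpha)/K)$. For every vertex $w$, the subgroup $\Gamma[w]$ of elements acting trivially outside $[w]$ is infinite.
\end{lemma}

\Pf The group $\Gamma[w]$ contains the direct product of the $\Gamma[w']$, where $w'$ runs over the vertices above $w$ on any one level. So it is enough to show that all these groups are nontrivial. Suppose not. Since $\Gamma$ is transitive on each level, there is $m_3\ge2$ such that
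\begin{equation}\label{triv}
\Gamma[w]=1\qquad\text{for all $w$ of level at least $m_3$.}
\end{equation}

For $n\ge2$, the number $c_n-\alpha$ is the product of the vertices of level $n$. These come in an even number of pairs $\pm v$, so it is a square in $K_\infty(f,\alpha)$. By Siegel's theorem the numbers $c_n-\alpha$ lie in infinitely many square classes of $K$. Hence infinitely many primes $\q$ ramify in $K_\infty(f,\alpha)$.

Let $\q$ be an odd ramified prime at which $c$ and $\alpha$ are integral. Let $\tau\ne1$ lie in the inertia group of a prime above $\q$; congruences will be taken modulo that prime. Call a vertex {\em active} if $\tau$ fixes it and exchanges its two children. The set of ends moved by $\tau$ is the disjoint union of the sets $[u]$ with $u$ active. The children $\pm\sqrt{u-c}$ of an active vertex $u$ are congruent, so $u\equiv c$. If $u$ has level $n$, then its ancestor at level $m$ is congruent to $c_{n+1-m}$. In particular $\alpha\equiv c_{n+1}$.

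Fix $m\geq 1$. For all but finitely many $\q$, the vertices of level $m$ are pairwise incongruent, and $\alpha$ is congruent to neither $c_j$ nor $f^j(\alpha)$ for $1\le j\le m$. Then all active levels are at least $m$, and two different active levels differ by more than $m$. Let $n_0$ be the lowest one. An active vertex of level $n_0$ has its level-$m$ ancestor congruent to $c_{n_0+1-m}$. An active vertex of level $n>n_0$ makes $\alpha$ periodic modulo $\q$, and has its level-$m$ ancestor congruent to the periodic residue $f^{n-m-n_0}(\alpha)$. At most one periodic residue maps to $\alpha$ under $f^m$. We conclude that
\begin{equation}\label{two}
\text{$\tau$ fixes level $m$ and is supported on at most two sets $[v]$ of that level.}
\end{equation}
If $0$ is periodic modulo $\q$, then $c_{n_0+1-m}$ is periodic too, and one set $[v]$ suffices.

Now fix $\q$ and $\tau$ as above for $m=m_3$. By \eqref{triv}, $0$ is not periodic modulo $\q$. So two distinct vertices of the same level cannot be congruent to the same $c_k$ with $k\ge1$. Indeed, their ancestors just above the branch point would be congruent and opposite, hence congruent to $0$, making $0$ periodic. Thus each level contains at most one active vertex, and at most $N\q$ vertices that are active or have an active vertex above them.

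Let $u$ be the lowest active vertex. The sets $[u']$ for the other active vertices have total measure at most $\mu([u])/7$. Let $\Omega_m$ be the union of the sets $[v]$ of level $m$ that meet one of these $[u']$. Then
$$\mu(\Omega_m)\le\mu([u])/7+2^{-m}N\q .$$
Choose $m$ greater than the level of $u$ with $\mu(\Omega_m)<\mu([u])$.

Applying \eqref{two} at another prime, we find $\tau'\ne1$ fixing level $m$ and supported on $[v]\cup[v']$, where $v,v'$ have level $m$. By \eqref{triv}, $v\ne v'$ and $\tau'$ is nontrivial on $[v]$. After conjugating $\tau'$, we may assume that $v$ lies above $u$. Then $v'$ does not, again by \eqref{triv}. The stabilizer of $u$ has index $1/\mu([u])$ in $\Gamma$, so each of its orbits contains at least a proportion $\mu([u])$ of level $m$. After a further conjugation by this stabilizer, we may assume that $[v']$ is disjoint from $\Omega_m$.

Now $\tau$ is the identity on $[v']$, and it moves $v$ to another vertex above $u$. Hence $\tau'^{-1}\tau\tau'\tau^{-1}$ is nontrivial on $[v]$ and is supported on $[v]\cup[\tau v]\subset[u]$. This contradicts \eqref{triv}. \done

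{\noindent\bf Proof of Theorem \ref{mainthree}:} We may take $f=x^2+c$ and $g=x^2+c'$, and must show that $c=c'$ and $\alpha=\beta$. Let $M$ be the common field, and now write $\Gamma=\Gal(M/L)$. This is an open subgroup of the Galois group of each tower, and it acts faithfully on the ends of each tree. Choose $m_1$ so that Lemma \ref{chain} holds for both.

We check that both actions are locally dense, using subscripts for stabilizers. Let $v$ have level at least $m_1$, and let $\xi=(v_n)\in[v]$. By Lemma \ref{rigid}, $\Gamma[v]$ is nontrivial. It is a closed normal subgroup of $\Gamma_v$, which is transitive on $[v]$. So it does not fix $\xi$. Thus $\Gamma[v]\Gamma_\xi$ is a closed subgroup of $\Gamma_v$ strictly containing $\Gamma_\xi$. By Lemma \ref{chain} it equals $\Gamma_{v_n}$ for some $n$. The orbit of $\xi$ under $\Gamma[v]$ is therefore the open set $[v_n]$.

Theorem \ref{rubin} now gives ends $(v_n)$ of $T(f,\alpha)$ and $(w_n)$ of $T(g,\beta)$ with the same stabilizer. They generate the same field over $L$. Choose $j\ge m_1$ with $v_{m_1}\in L(w_j)$. By Lemma \ref{chain}, $L(w_j)=L(v_i)$ for some $i\ge m_1$, and comparing degrees gives $L(w_{j+n})=L(v_{i+n})$ for all $n\ge0$. Hence
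$$\sigma v_{i+n}\longmapsto\sigma w_{j+n}\qquad(\sigma\in\Gamma_{v_i},\ n\ge0)$$
is a well-defined $L(v_i)$-isomorphism $T(f,v_i)\to T(g,w_j)$. By Proposition \ref{quad}, $f=g$ and $v_i=w_j$.

By symmetry we may assume $i\le j$, so that $\beta=f^{j-i}(\alpha)$. If $i<j$, then $T(f,\beta)$ has a vertex $w\ne\alpha$ of level $j-i$. The nontrivial group $\Gamma[w]$ acts trivially on $T(f,\alpha)$, and hence on $M$, which is absurd. So $i=j$ and $\alpha=\beta$. \done

{\noindent\bf Proof of Corollary \ref{primes}:} By Chebotarev's theorem, the density in question is the proportion of elements of the Galois group of the product $f^n\cdot g^n$ that fix a root of exactly one of the two factors. Suppose that it is zero for some $n$. The elements fixing every root of $g^n$ then induce a normal subgroup of the Galois group of $f^n$, each member of which fixes a root. That Galois group is a transitive $2$-group. A nontrivial normal subgroup would contain a nontrivial central element, and such an element fixes no root. So the subgroup is trivial, and the splitting field of $f^n$ lies in that of $g^n$. By symmetry the two fields are equal.

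If this happens for infinitely many $n$, then $\Q_\infty(f,0)=\Q_\infty(g,0)$. Theorem \ref{mainthree} gives $g(x)=af(x/a)$ for some $a\in\Q^*$. Both polynomials are monic, so $a=1$ and $f=g$. \done

\begin{thebibliography}{99}

\bibitem{baker} M. Baker, A lower bound for average values of dynamical Green's functions, {\em Math. Res. Lett.} 13 (2006), 245--257.

\bibitem{bem} J. Belk, L. Elliott and F. Matucci, A short proof of Rubin's theorem, arXiv:2203.05930.

\bibitem{bghkst} R. L. Benedetto, D. Ghioca, B. Hutz, P. Kurlberg, T. Scanlon and T. J. Tucker, Periods of rational maps modulo primes, {\em Math. Ann.} 355 (2013), 637--660.

\bibitem{ch} J. Cullinan and F. Hajir, Ramification in iterated towers for rational functions, {\em Manuscripta Math.} 137 (2012), 273--286.

\bibitem{faltings} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, {\em Invent. Math.} 73 (1983), 349--366.

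\bibitem{gny} D. Ghioca, K. D. Nguyen and H. Ye, The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps, {\em J. Eur. Math. Soc.} 21 (2019), 1571--1594.

\bibitem{hb} D. R. Heath-Brown, The density of rational points on curves and surfaces, {\em Ann. of Math.} 155 (2002), 553--598.

\bibitem{jsx} Z. Ji, J. Song and J. Xie, Exceptional maps and abelian points in backward orbits, arXiv:2609.24701.

\bibitem{jones} R. Jones, The density of prime divisors in the arithmetic dynamics of quadratic polynomials, {\em J. Lond. Math. Soc.} 78 (2008), 523--544.

\bibitem{ln} Y. Lavreniuk and V. Nekrashevych, Rigidity of branch groups acting on rooted trees, {\em Geom. Dedicata} 89 (2002).

\bibitem{looper} N. R. Looper, Arakelov--Green's functions for dynamical systems on projective varieties, arXiv:2404.06981.

\bibitem{odoni} R. W. K. Odoni, On the prime divisors of the sequence $w_{n+1}=1+w_1\cdots w_n$, {\em J. London Math. Soc.} 32 (1985), 1--11.

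\bibitem{pak} F. Pakovich, Polynomial semiconjugacies, decompositions of iterations, and invariant curves, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} 17 (2017), 1417--1446.

\bibitem{pt} W. Peng and T. J. Tucker, Towards a theory of isogeny for arboreal representations, arXiv:2612.43359.

\bibitem{rubin} M. Rubin, On the reconstruction of topological spaces from their groups of homeomorphisms, {\em Trans. Amer. Math. Soc.} 312 (1989), 487--538.

\bibitem{silverman} J. H. Silverman, Integer points, Diophantine approximation, and iteration of rational maps, {\em Duke Math. J.} 71 (1993), 793--829.

\bibitem{xy} J. Xie and Z. Yang, Faltings' isogeny theorem via equidistribution, arXiv:2609.10302.

\bibitem{yap} J. W. Yap, Quantitative equidistribution of small points for canonical heights, arXiv:2410.21679.

\bibitem{yuan} X. Yuan, Big line bundles over arithmetic varieties, {\em Invent. Math.} 173 (2008), 603--649.

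\end{thebibliography}

\end{document}
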